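\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Inv}{\mathrm{Inv}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\les}{\lesssim}
\newcommand{\eps}{\varepsilon}
\newcommand{\kk}{\kappa}
\newcommand{\s}{\sigma}
\newcommand{\ta}{\theta}
\newcommand{\Dl}{\Delta}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\wh}{\widehat}

\begin{document}

\title[The $\SU(2)$ Wess-Zumino-Witten field on the circle]
{On the $\SU(2)$ Wess-Zumino-Witten field on the circle
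as an imaginary multiplicative chaos}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct the field of the $\SU(2)$ Wess-Zumino-Witten model, restricted to the unit circle, as a random matrix-valued distribution. It is the limit of explicit random loops in $\SU(2)$ after a multiplicative renormalization, and it gives, for this group, the non-abelian imaginary chaos proposed by Baverez (2026). For every real level $k>1$, we prove convergence and identify the moments of \emph{all} orders with the single-valued solutions of the Knizhnik-Zamolodchikov equations. In particular, the limit is conformally covariant and $\SU(2)\times\SU(2)$-invariant in law. We also show that there is no limit when $0<k\le1$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Wess-Zumino-Witten field}

We consider the Wess-Zumino-Witten model (WZW) at level $k$, the conformal field theory of an $\SU(2)$-valued field $g$ on the plane \cite{Wit, KZ}. Set
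\[
\kk=k+2\qquad\text{and}\qquad \Dl=\frac{3}{2\kk}.
\]
The number $\Dl$ is the scaling dimension of $g$. The model is described by its correlation functions $W_n=\jb{g(z_1)\otimes\cdots\otimes g(z_n)}$. They are defined on the set $\Conf_n$ of $n$-tuples of distinct points of $\C$, and take values in the endomorphisms of $V_n=(\C^2)^{\otimes n}$.

Let $Q$ be the orthogonal projection onto the space $\Inv_n\subset V_n$ of $\SU(2)$-invariant vectors. Let $P_{jl}$ be the orthogonal projection onto the invariant line (the singlet) in the $j$th and $l$th factors, and set $\Omega_{jl}=\frac12-2P_{jl}$. Then $W_0=1$, $W_n=0$ for odd $n$, and for even $n\ge2$ the following properties hold \cite{KZ}.

\begin{itemize}
\item[(W1)] $W_n$ is smooth and single-valued on $\Conf_n$, it is equivariant under simultaneous permutations of the points and the tensor factors, and $QW_n=W_nQ=W_n$.
\item[(W2)] $W_n$ solves the Knizhnik-Zamolodchikov equations (KZ):
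\[
\kk\,\partial_{z_j}W_n=\sum_{l\ne j}\frac{\Omega_{jl}W_n}{z_j-z_l},
\qquad
\kk\,\partial_{\bar z_j}W_n=\sum_{l\ne j}\frac{W_n\Omega_{jl}}{\bar z_j-\bar z_l}.
\]
\item[(W3)] $|z_1-z_2|^{2\Dl}W_n\to P_{12}\otimes W_{n-2}(z_3,\dots,z_n)$ as $z_1\to z_2$.
\end{itemize}
These conditions make sense for every real $k>0$. We will see that they determine the family $\{W_n\}$, and we take them as its definition.

The Euclidean action of the model is not real, so its path integral does not define a probability measure. The rigorous theory is accordingly algebraic; see \cite{TK, EFK}. Guillarmou, Kupiainen, and Rhodes \cite{GKR} gave a probabilistic construction of a related model, in which $\SU(2)$ is replaced by hyperbolic space.

Positivity is expected to return when $g$ is restricted to the unit circle $\T$, because the two discs bounded by $\T$ contribute complex conjugate amplitudes. Formally, the law of $g|_\T$ has density $|\det A(g)|^{2k}$ with respect to a non-existent Haar measure on the loop group, where $A(g)$ is the Toeplitz operator with symbol $g$; see \cite{Gaw, Pi1}. Measures of this kind were studied by Pickrell \cite{Pi1, Pi3} on completions of the complexified loop group, and by Baverez \cite{Ba1} on holomorphic forms in the disc. Neither setting provides the field $g$ on $\T$ itself.

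For the group $\mathrm U(1)$, this field is the imaginary Gaussian multiplicative chaos $:\!e^{i\beta X}\!:$ of a log-correlated Gaussian field $X$; see \cite{LRV, JSW}. Much less is known in the non-abelian case. Chevillard, Rhodes, and Vargas \cite{CRV} constructed a chaos with values in positive matrices from a Gaussian matrix field. Recently, Baverez \cite{Ba2} constructed a positive matrix-valued chaos on $\T$ from the measures of \cite{Ba1}, for any compact group, in the $L^2$-phase. His proof rests on differential equations of KZ type for the one- and two-point functions. In \cite[Section 1.2]{Ba2}, he proposed the construction of an imaginary version, a matrix-valued distribution representing the loop itself.

Our goal is to carry out this construction for $\SU(2)$ in its defining representation, in the optimal range of levels, and to prove that the resulting random distribution is the WZW field.

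\subsection{Renormalization of the random loops}

Let
\[
\s=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
\s^+=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad
\s^-=\begin{pmatrix}0&0\\1&0\end{pmatrix}.
\]
For $\zeta\in\C$ and $t>0$, define a matrix in $\SU(2)$ and a probability measure on $\C$ by
\[
u(\zeta)=\frac{1+\zeta\s^+-\bar\zeta\s^-}{\sqrt{1+|\zeta|^2}}
\qquad\text{and}\qquad
d\nu_t(\zeta)=\frac t\pi\,\frac{d^2\zeta}{(1+|\zeta|^2)^{1+t}}.
\]
Fix $k>0$. We take the following independent random variables: $h$ with the Haar distribution on $\SU(2)$ and, for $m\ge1$, $\eta_m$ with law $\nu_{\kk m+1}$, $\zeta_m$ with law $\nu_{\kk m-1}$, and a centered circular complex Gaussian $\chi_m$ with $\E|\chi_m|^2=(2\kk m)^{-1}$. For $z\in\T$ and $0\le M\le N$, set
\begin{align*}
U^+_{M,N}(z)&=u(\eta_{M+1}z^{M+1})\cdots u(\eta_Nz^N),\\
U^0_{M,N}(z)&=\exp\Big(i\s\sum_{M<m\le N}(\chi_mz^m+\bar\chi_mz^{-m})\Big),\\
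U^-_{M,N}(z)&=u(\zeta_Nz^{-N})\cdots u(\zeta_{M+1}z^{-M-1}).
\end{align*}
Our random loop is the smooth map $g_N:\T\to\SU(2)$ given by
\begin{equation}\label{gN}
g_N=h\,U^+_{0,N}U^0_{0,N}U^-_{0,N}.
\end{equation}
This is a root subgroup factorization in the sense of Pickrell \cite{Pi2}. In these coordinates, $|\det A(g)|^2$ is a product over the modes \cite{Pi2, BP}. The laws above form the product measure that Pickrell proposed on this basis \cite{Pi3}, with the zero modes collected in $h$.

The expectation of the $m$th factor of $U^\eps_{0,N}$, $\eps\in\{+,0,-\}$, is a scalar $\mu_m^\eps$:
\begin{equation}\label{mu}
\mu_m^\pm=\frac{2(\kk m\pm1)}{2(\kk m\pm1)+1},\qquad
\mu_m^0=e^{-\frac1{2\kk m}},\qquad
\mu^\eps_m=1-\frac1{2\kk m}+O(m^{-2}).
\end{equation}
Thus the oscillations of $g_N$ damp its local averages by a factor of order $N^{-\Dl}$. We compensate by setting
\begin{equation}\label{Theta}
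\Theta_N=\gamma_Ng_N,\qquad
\gamma_N=c_\kk\prod_{m=1}^N(\mu_m^+\mu_m^0\mu_m^-)^{-1}\sim N^\Dl .
\end{equation}
Then $\Theta_N$ is a martingale in $N$. The constant $c_\kk>0$ only normalizes the two-point function. It is fixed by
\begin{equation}\label{ck}
\lim_{N\to\infty}\gamma_N^2\prod_{\substack{m\le N\\ m\text{ odd}}}
\frac{\kk m-2}{\kk m+2}\,e^{-\frac2{\kk m}}=2^{-2\Dl}.
\end{equation}
This is possible because the $m$th mode contributes $3(-1)^m/(\kk m)+O(m^{-2})$ to the logarithm of the left-hand side. For the same reason, $c_\kk^2$ extends holomorphically to $\operatorname{Re}\kk>2$.

Note that $k>1$ is equivalent to $\Dl<\frac12$. We write $\mathcal C^{-s}=B^{-s}_{\infty,\infty}(\T;\C^{2\times2})$.

\begin{proposition}\label{PROP:chaos}
Let $k>1$, $s>\Dl$, and $2\le p<\infty$. Then $\Theta_N$ converges to a limit $\Theta$ in $L^p(\PP;\mathcal C^{-s})$, and almost surely in $\mathcal C^{-s}$. Moreover,
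\begin{equation}\label{tail}
\|\jb{\Theta,\psi}\|_{L^p(\PP)}\le C_k\,p^{\Dl}\,\|\psi\|_{L^2}
\end{equation}
for every $\psi\in C^\infty(\T)$.
\end{proposition}

The factors in \eqref{gN} do not commute, so no Gaussian formula for the moments is available. The proof of Proposition \ref{PROP:chaos} uses instead an orthogonality relation which holds for every realization of the loop (Lemma \ref{LEM:orth}).

\subsection{Main results}

Our main result identifies the law of $\Theta$.

\begin{theorem}\label{THM:main}
\textup{(i)} Let $k>0$. There is exactly one family $\{W_n\}$ satisfying \textup{(W1)--(W3)}, and for every $n\ge1$,
\[
\lim_{N\to\infty}\E\big[\Theta_N(z_1)\otimes\cdots\otimes\Theta_N(z_n)\big]=W_n(z_1,\dots,z_n),
\]
locally uniformly on $\T^n\cap\Conf_n$.

\textup{(ii)} Let $k>1$. For all $\psi_1,\dots,\psi_n\in C^\infty(\T)$,
\begin{equation}\label{moments}
\E\big[\jb{\Theta,\psi_1}\otimes\cdots\otimes\jb{\Theta,\psi_n}\big]
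=\int_{[0,2\pi]^n}W_n(e^{i\ta_1},\dots,e^{i\ta_n})\prod_{j=1}^n\psi_j(e^{i\ta_j})\,d\ta,
\end{equation}
where the integral converges absolutely. These moments determine the law of $\Theta$ among random distributions with values in the real span of $\SU(2)$. Each of
\[
h_1\Theta h_2,\qquad \Theta^*,\qquad |\varphi'|^{\Dl}\,\Theta\circ\varphi
\]
has the same law as $\Theta$, for $h_1,h_2\in\SU(2)$ and any M\"obius automorphism $\varphi$ of the disc.
\end{theorem}

In particular, Theorem \ref{THM:main} covers the unitary WZW models at all integer levels $k\ge2$. The approximations \eqref{gN} visibly have only the left $\SU(2)$ symmetry and the rotation symmetry; the others are obtained in the limit.

The proof has three ingredients. The first is a bound on the $n$-point function by nearest neighbor distances (Lemma \ref{LEM:corr}). In the abelian case, bounds of this type express cancellation between nearby charges; see \cite{GP, HS, JSW} and \cite[Lemma 2.5]{ORSW}. Here we obtain the bound by averaging a product of non-commuting matrices over dyadic blocks.

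The second ingredient is algebraic. After taking expectations, the factors of $g_N$ become the difference operators that Tarasov and Varchenko \cite{TV} showed to be compatible with the trigonometric KZ equations; see also \cite{EV}. This yields a differential equation for the limit. We prove the rank one identity that we need.

The differential equation has many solutions. The third ingredient selects the right one, by showing that two colliding points decouple from the others in the singlet channel (Lemma \ref{LEM:fusion}). We prove this for large $k$ and reach all $k>0$ by analyticity.

The restriction $k>1$ in the construction of $\Theta$ cannot be relaxed.

\begin{proposition}\label{PROP:div}
Let $0<k\le1$ and let $\psi\in C^\infty(\T)$ be non-zero. Then the sequence of random matrices $\jb{\Theta_N,\psi}$ is not tight.
\end{proposition}

\begin{remark}
The solutions of (W1)--(W3) are classical objects, and we claim no novelty for their existence or uniqueness, which we prove along the way. The new statements are the construction of $\Theta$, its identification, and the sharp range of $k$. Characterizing a solution by collapsing neighboring points is a familiar idea for the null-state equations of conformal field theory; see \cite{FK}.
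\end{remark}

\begin{remark}
We do not treat other groups or higher spins. We also neither prove nor use that the product measure behind \eqref{gN} coincides with the measures of \cite{Pi1, Ba1}. The identification of $\Theta$ is made through its correlation functions. For a description of \emph{real} Gaussian chaos on $\T$ by independent coefficients of a similar kind, namely Verblunsky coefficients, see \cite{CN}.
\end{remark}

\noindent
{\bf Notations:}
We write $\jb{\Theta,\psi}=\int_0^{2\pi}\Theta\psi\,d\ta$, $z_j=e^{i\ta_j}$, $\ta_{jl}=\ta_j-\ta_l$, and $\partial_j=\partial/\partial\ta_j$. The operators $\s_j,\s_j^\pm$ act on the $j$th factor of $V_n$, and $\Sigma^\pm=\sum_j\s_j^\pm$. With this notation,
\[
\Omega_{jl}=\s_j^+\s_l^-+\s_j^-\s_l^++\tfrac12\s_j\s_l,
\qquad\text{and}\qquad
\sum_{l\ne j}\Omega_{jl}=-\tfrac32\ \text{ on }\Inv_n .
\]
We denote by $V_n^0$ the kernel of $\sum_j\s_j$, and by $A^{\mathsf T}$ the transpose of $A$ in the standard basis. Implicit constants in $\les$, $\sim$, and $O(\cdot)$ may depend on $\kk$ and $n$.

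\section{On the non-abelian imaginary chaos}

In this section, we prove Proposition \ref{PROP:chaos} and show that the correlation functions of $\Theta_N$ converge.

\subsection{Preliminary results}

Write $u(\zeta)=a+v\s^+-\bar v\s^-$ with $a>0$. Under $\nu_t$, the phase of $v$ is uniform and $a^2=1-|v|^2$ has density $ts^{t-1}$ on $(0,1)$. This gives \eqref{mu}, as well as
\begin{equation}\label{vtail}
\nu_t(|v|^2>y)\le e^{-ty},\qquad 0\le1-a\le|v|^2 .
\end{equation}
Also $u(\zeta z^{-m})^{\mathsf T}=u(-\bar\zeta z^m)$. Hence $(U^-_{M,N})^{\mathsf T}$ is a product of the same form as $U^+_{M,N}$, with $\kk m-1$ in place of $\kk m+1$.

The first lemma is an analogue of the orthogonality of the polynomials generated by the Szeg\H o recursion.

\begin{lemma}\label{LEM:orth}
For any values of the $\eta_m$, the functions $z^mU^+_{M,m-1}\s^+$, $m>M$, are orthogonal in $L^2(\T;\C^{2\times2})$, and each has squared norm $2\pi$. The same holds for the functions $z^{-m}U^+_{M,m-1}\s^-$, $m>M$.
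\end{lemma}

\begin{proof}
The norms are as stated by unitarity. For $m<m'$, the inner product of the two corresponding functions of the first family is $\int z^{m'-m}B_{11}\,d\ta$, where
\[
B=u(\eta_mz^m)\cdots u(\eta_{m'-1}z^{m'-1}).
\]
The entry $B_{11}$ is a combination of monomials $z^{l_1-l_2+\dots+l_{2q-1}-l_{2q}}$ with $m\le l_1<\dots<l_{2q}\le m'-1$. Each exponent is at least $m-m'+1$, so the integral vanishes. The second family is treated in the same way, since $B_{22}=\overline{B_{11}}$.
\end{proof}

\begin{lemma}\label{LEM:conc}
Let $k>0$, $1\le M<N\le2M$, and $\wh U^\eps=U^\eps_{M,N}/\prod_{M<m\le N}\mu^\eps_m$. For deterministic $q\in L^2(\T;\C^{2\times2})$ and $p\ge2$,
\[
\Big\|\int\tr\big(q(\wh U^\eps-1)\big)d\ta\Big\|_{L^p(\PP)}\les\sqrt{p/M}\,\|q\|_{L^2}.
\]
\end{lemma}

\begin{proof}
Assume $\|q\|_{L^2}=1$ and denote the integral by $X$. It has mean zero. Since $\prod_{M<m\le2M}\mu_m^\eps\sim1$, we have $|X|\les1$.

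For $\eps=0$, Parseval's identity shows that $X$ is a Lipschitz function of $(\chi_m)\in\ell^2$ with constant $O(1)$. Each $\chi_m$ has variance $O(M^{-1})$, so the claim follows from Gaussian concentration.

By transposition, it remains to consider $\eps=+$. Let $a_m,v_m$ be the entries of $u(\eta_m)$, and let $\lambda_m=\prod_{M<l\le m}(\mu_l^+)^{-1}\les1$. Then $X$ is the sum of the martingale differences
\[
d_m=\lambda_m\big((a_m-\mu_m^+)A_m+v_mB_m-\bar v_mC_m\big),\qquad M<m\le N,
\]
where $A_m$, $B_m$, $C_m$ are the integrals of
\[
\tr(qU^+_{M,m-1}),\qquad z^m\tr(qU^+_{M,m-1}\s^+),\qquad z^{-m}\tr(qU^+_{M,m-1}\s^-).
\]
We have $|A_m|\les1$. By Lemma \ref{LEM:orth} and Bessel's inequality, $\sum_m(|B_m|^2+|C_m|^2)\les1$ for every realization.

By \eqref{vtail}, the centered variables $v_m$ and $a_m-\mu_m^+$ are sub-Gaussian at scale $M^{-1/2}$ and sub-exponential at scale $M^{-1}$, respectively. Using the Cauchy-Schwarz inequality to separate them, we obtain
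\[
\E\big[e^{\operatorname{Re}(\lambda d_m)}\,\big|\,\eta_l,\ l<m\big]
\le\exp\Big(C|\lambda|^2\big(M^{-2}+M^{-1}(|B_m|^2+|C_m|^2)\big)\Big)
\]
for $\lambda\in\C$ with $|\lambda|\le cM$. The sum of these exponents is at most $C'|\lambda|^2/M$ for every realization. The associated exponential supermartingale thus gives $\E e^{\operatorname{Re}(\lambda X)}\le e^{C'|\lambda|^2/M}$. For $|\lambda|>cM$, the same bound, with a larger constant, follows from $|X|\les1$. Hence $X$ is sub-Gaussian at scale $M^{-1/2}$.
\end{proof}

Next, we study the averages of the individual factors. Set
\[
b(t)=\int u(\zeta)^{\otimes n}d\nu_t(\zeta)
\qquad\text{and}\qquad
Y_j=\sum_{l\ne j}(\s_j^+\s_l^--\s_j^-\s_l^+).
\]

\begin{lemma}\label{LEM:b}
\textup{(i)} The operator $b(t)$ commutes with $\sum_j\s_j$ and with every $\Omega_{jl}$. It is a rational function of $t$ without poles in $\operatorname{Re}t>0$, and
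\begin{equation}\label{bexp}
b(t)=1-\frac1t\Big(\frac n2+\sum_{j\ne l}\s_j^+\s_l^-\Big)+O(|t|^{-2})
\qquad\text{as }|t|\to\infty.
\end{equation}

\textup{(ii)} Let $n$ be even. On the spin $J$ component of $V_n^0$, the operator $b(t)$ is multiplication by $\beta_J(t)=\prod_{q=1}^J\frac{t-q}{t+q}$. In particular, $b(1)=Q$ on $V_n^0$. Moreover,
\begin{equation}\label{TV}
(t\s_j+Y_j)\,b(t)=b(t)\,(t\s_j-Y_j)\qquad\text{on }V_n^0.
\end{equation}
\end{lemma}

\begin{proof}
(i) The first commutation follows from the rotation invariance of $\nu_t$. The second holds because $\Omega_{jl}$ commutes with $\SU(2)$. After averaging over the phase, the entries of $u(\zeta)^{\otimes n}$ are combinations of $a^{n-2q}(1-a^2)^q$ with integers $0\le q\le n/2$. Their expectations are rational in $t$, with no poles in $\operatorname{Re}t>0$.

For real $t$, write $u(\zeta)^{\otimes n}=\exp(\xi\Sigma^+-\bar\xi\Sigma^-)$. Here $\xi$ has uniform phase, $\E|\xi|^2=t^{-1}+O(t^{-2})$, and $\E|\xi|^4=O(t^{-2})$. Taylor's formula gives
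\[
b(t)=1-\tfrac1{2t}(\Sigma^+\Sigma^-+\Sigma^-\Sigma^+)+O(t^{-2}),
\]
which is \eqref{bexp}. By rationality, the expansion also holds for complex $t$.

(ii) In the representation of spin $J$, the matrix element of $u(\zeta)$ at the vector of weight zero is $L_J(2a^2-1)$, where $L_J$ is the Legendre polynomial. Rodrigues' formula gives $\int_0^1L_J(2s-1)\,ts^{t-1}ds=\beta_J(t)$.

By the Clebsch-Gordan rule, $\s_j$ maps spin $J$ into spins $J-1$, $J$, and $J+1$. On $V_n^0$ the middle component vanishes. Indeed, $(\s^+-\s^-)^{\otimes n}$ anticommutes with $\s_j$, and it acts as $(-1)^J$ on the spin $J$ part of $V_n^0$.

On this part we have $\Sigma^+\Sigma^-=J(J+1)$, while $[\Sigma^+\Sigma^-,\s_j]=-2Y_j$. Thus $Y_j=-J\s_j$ on the block from spin $J-1$ to spin $J$, and $Y_j=J\s_j$ on the block from $J$ to $J-1$. On both blocks, \eqref{TV} reduces to $(t-J)\beta_{J-1}=(t+J)\beta_J$.
\end{proof}

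Given points $z_1,\dots,z_n\in\T$, let $Z=\exp\big(\frac i2\sum_j\ta_j\s_j\big)$ and
\[
T^\pm_m=Z^mb(\kk m\pm1)Z^{-m},\qquad
T_m^0=\exp\Big(-\frac1{2\kk m}\sum_{j,l}\s_j\s_l\cos(m\ta_{jl})\Big).
\]
Set $\Pi^\eps_{M,N}=T^\eps_{M+1}\cdots T^\eps_N$. Since $Z\s_j^\pm Z^{-1}=z_j^{\pm1}\s_j^\pm$, independence gives
\begin{equation}\label{G}
G_{n,N}:=\E\big[g_N(z_1)\otimes\cdots\otimes g_N(z_n)\big]
=Q\,\Pi^+_{0,N}\Pi^0_{0,N}(\Pi^-_{0,N})^{\mathsf T}.
\end{equation}
For real $\kk$, each $T_m^\eps$ is an average of unitary operators, hence a contraction. The formulas for $T_m^\eps$ also make sense for $\operatorname{Re}\kk>2$, and by \eqref{bexp},
\begin{equation}\label{Texp}
T^\eps_m=1-\frac1{\kk m}\Big(\frac n2+\sum_{j\ne l}e^{im\ta_{jl}}X^\eps_{jl}\Big)+O(m^{-2}),
\end{equation}
uniformly in $\ta$, where $X^\pm_{jl}=\s_j^+\s_l^-$ and $X^0_{jl}=\frac12\s_j\s_l$.

For $I\subset\{1,\dots,n\}$, let $T^{\eps,I}_m$ and $\Pi^{\eps,I}_{M,N}$ be the same operators for the points indexed by $I$, acting on the corresponding factors. If $I$ is a singleton, then $T_m^{\eps,I}=\mu_m^\eps$.

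\begin{lemma}\label{LEM:dec}
Let $\mathcal P$ be a partition of $\{1,\dots,n\}$ and let $0<\delta\le2$. Suppose that $|z_j-z_l|\ge\delta$ whenever $j$ and $l$ lie in different parts. For $1\le M<N\le2M$,
\[
\Big\|\Pi^\eps_{M,N}-\bigotimes_{I\in\mathcal P}\Pi^{\eps,I}_{M,N}\Big\|\les\frac1{M\delta},
\]
locally uniformly in $\operatorname{Re}\kk>2$. For real $\kk$, this holds for all $N>M$.
\end{lemma}

\begin{proof}
Drop $\eps$ and let $\tilde T_m=\bigotimes_IT^I_m$. The difference equals $\sum_{M<m\le N}L_m(T_m-\tilde T_m)\tilde L_m$, where $L_m=T_{M+1}\cdots T_{m-1}$ and $\tilde L_m=\tilde T_{m+1}\cdots\tilde T_N$. By \eqref{Texp}, both sequences are bounded and have increments $O(M^{-1})$. Moreover, $T_m-\tilde T_m$ is $O(m^{-2})$ plus a sum of terms $-(\kk m)^{-1}e^{im\ta_{jl}}X_{jl}$ with $j,l$ in different parts.

The sequence $m^{-1}L_mX_{jl}\tilde L_m$ has supremum and total variation $O(M^{-1})$, and the partial sums of $e^{im\ta_{jl}}$ are $O(\delta^{-1})$. Summation by parts proves the bound. For real $\kk$, all factors are contractions, so the errors from successive dyadic blocks add up.
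\end{proof}

\subsection{Estimates on the random loops}

\begin{proof}[Proof of Proposition \ref{PROP:chaos}]
Let $1\le M<N\le2M$. With the notation of Lemma \ref{LEM:conc},
\begin{align*}
\Theta_N-\Theta_M=\gamma_MhU^+_{0,M}\Big(&(\wh U^+-1)U^0_{0,M}\wh U^0\wh U^-\\
&+U^0_{0,M}(\wh U^0-1)\wh U^-+U^0_{0,M}(\wh U^--1)\Big)U^-_{0,M}.
\end{align*}
In each term, the factor $\wh U^\eps-1$ is independent of the other factors, which are bounded. Condition on them and apply Lemma \ref{LEM:conc}. Together with the pointwise bound $|\Theta_N-\Theta_M|\les M^\Dl$, this gives, for every $k>0$,
\begin{equation}\label{block}
\|\jb{\Theta_N-\Theta_M,\psi}\|_{L^p(\PP)}
\les M^\Dl\min\big(\|\psi\|_{L^1},\sqrt{p/M}\,\|\psi\|_{L^2}\big).
\end{equation}

Now let $\Dl<\frac12$, and choose $\Dl<\alpha<\min(s,\frac12)$. We may assume that $\alpha+\frac1p<s$. The kernel of the Littlewood-Paley projector $\mathbf P_L$ onto frequencies of size $L$ has $L^1$-norm $O(1)$ and $L^2$-norm $O(L^{1/2})$. Hence \eqref{block} yields
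\[
\sup_z\|\mathbf P_L(\Theta_N-\Theta_M)(z)\|_{L^p(\PP)}\les_pM^{\Dl-\alpha}L^\alpha .
\]
Using the embedding $B_{p,p}^{1/p-s}\subset\mathcal C^{-s}$, we obtain
\[
\|\Theta_N-\Theta_M\|_{L^p(\PP;\mathcal C^{-s})}\les_pM^{\Dl-\alpha}.
\]
This is summable over dyadic $M$, so $\Theta_N$ converges in $L^p(\PP;\mathcal C^{-s})$. Almost sure convergence follows from Doob's maximal inequality. Finally, \eqref{tail} follows from \eqref{block}, since the sum of $M^\Dl\min(1,\sqrt{p/M})$ over dyadic $M$ is $O(p^\Dl)$.
\end{proof}

We turn to the correlation functions. Define
\[
\wh\Pi^\eps_N=\Pi^\eps_{0,N}\prod_{m\le N}(\mu_m^\eps)^{-n},
\qquad
F_{n,N}=\gamma_N^nG_{n,N}=c_\kk^n\,Q\,\wh\Pi^+_N\wh\Pi^0_N(\wh\Pi^-_N)^{\mathsf T}.
\]
For odd $n$, we have $Q=0$ and hence $F_{n,N}=0$. From now on, $n\ge2$ is even.

\begin{lemma}\label{LEM:corr}
As $N\to\infty$, each $\wh\Pi^\eps_N$ converges to a limit $\wh\Pi^\eps$, locally uniformly for distinct points and $\operatorname{Re}\kk>2$. In particular, $F_{n,N}$ converges to a limit $F_n$ which is analytic in $\kk$.

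Let $r_j=\min_{l\ne j}|z_j-z_l|$ and $\rho=\min_jr_j$. For real $\kk>2$,
\begin{equation}\label{ons}
\|F_{n,N}\|\les\prod_{j=1}^nr_j^{-\Dl}
\qquad\text{and}\qquad
\|F_n-F_{n,N}\|\les\frac1{N\rho}\prod_{j=1}^nr_j^{-\Dl}.
\end{equation}
\end{lemma}

\begin{proof}
Lemma \ref{LEM:dec}, applied to the partition into singletons, gives
\begin{equation}\label{tailblock}
\Pi^\eps_{M,N}\prod_{M<m\le N}(\mu^\eps_m)^{-n}=1+O\big((M\rho)^{-1}\big),\qquad M<N\le2M.
\end{equation}
The errors are summable over dyadic $M$, which proves convergence.

Let $\kk$ be real. For dyadic $M$, let $I_M=\{j:r_j\ge M^{-1}\}$. Apply Lemma \ref{LEM:dec} to the partition formed by the singletons of $I_M$ and by the complement of $I_M$. The operator attached to the complement is a contraction. Hence the left-hand side of \eqref{tailblock} has norm at most
\[
\Big(1+C\sum_{j\in I_M}\frac1{Mr_j}\Big)\prod_{M<m\le N}(\mu_m^\eps)^{-(n-|I_M|)}.
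\]
We multiply these bounds over the dyadic blocks. The first factors have a bounded product, because $\sum_M\sum_{j\in I_M}(Mr_j)^{-1}\le2n$. In the second factors, the index $j$ contributes at most $\prod_{m\le2/r_j}(\mu_m^\eps)^{-1}\les r_j^{-1/(2\kk)}$. Thus
\[
\|\wh\Pi_N^\eps\|\les\prod_jr_j^{-1/(2\kk)}.
\]
The product of the three bounds is the first estimate in \eqref{ons}. The second estimate follows from the first when $N\rho\le1$. When $N\rho>1$, it follows from \eqref{tailblock} and the bound on $\wh\Pi^\eps_N$.
\end{proof}

\section{Proofs of the main results}

In Subsection \ref{SUB:eq}, we derive a differential equation for $F_n$ and study the collision of two points. We prove Theorem \ref{THM:main} in Subsection \ref{SUB:id} and Proposition \ref{PROP:div} in Subsection \ref{SUB:div}.

\subsection{Differential equations and other useful lemmas}\label{SUB:eq}

All the factors in \eqref{G} commute with $\sum_j\s_j$, and $\Inv_n\subset V_n^0$. We may thus regard $F_n=QF_n$ as an operator on $V_n^0$. Set
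\[
R_j=\frac12\sum_{l\ne j}\cot\big(\tfrac{\ta_{jl}}2\big)\Omega_{jl},
\qquad
\Lambda_j=\frac14\sum_{l\ne j}\cot\big(\tfrac{\ta_{jl}}2\big)\s_j\s_l,
\qquad
K_j=\frac i2(\s_j-Y_j).
\]
Since $Y_j+\s_j=\s_j^+\Sigma^--\s_j^-\Sigma^+$ and $Y_j-\s_j=\Sigma^-\s_j^+-\Sigma^+\s_j^-$, we have
\begin{equation}\label{YQ}
(Y_j+\s_j)Q=0\qquad\text{and}\qquad QK_j=0.
\end{equation}

\begin{lemma}\label{LEM:ode}
Let $\kk>2$. At distinct points, $F_n$ is smooth and
\begin{equation}\label{ode}
\kk\,\partial_jF_n=R_jF_n+F_n(R_j+K_j).
\end{equation}
\end{lemma}

\begin{proof}
Fix $j$ and let $R^\pm=R_j\pm\frac i2Y_j$. With $c=\cot(\ta_{jl}/2)$, the coefficients of $\s_j^+\s_l^-$ and $\s_j^-\s_l^+$ in $R^\pm$ are $\frac12(c\pm i)$ and $\frac12(c\mp i)$. Since $e^{i\ta_{jl}}(c-i)=c+i$, we have $ZR^-Z^{-1}=R^+$. Consider the differential operators
\[
\nabla^\pm(t)=\kk\,\partial_j-R^\pm+\tfrac i2t\s_j
\]
on $V_n^0$-valued functions. By Lemma \ref{LEM:b} and $\partial_jZ=\frac i2\s_jZ$,
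\begin{equation}\label{inter}
\nabla^-(t)\circ b(t)=b(t)\circ\nabla^+(t)
\qquad\text{and}\qquad
\nabla^+(t)\circ Z=Z\circ\nabla^-(t+\kk).
\end{equation}
Let $A_N=Q\wh\Pi_N^+$ and $B_N=\wh\Pi_N^-$. Up to scalars independent of $\ta$, they are equal to
\[
b(1)\,Zb(\kk+1)\cdots Zb(\kk N+1)\,Z^{-N}
\qquad\text{and}\qquad
Zb(\kk-1)\cdots Zb(\kk N-1)\,Z^{-N}.
\]
Using \eqref{inter}, move $\nabla^-(1)$ through the first product and $\nabla^+(-1)$ through the second. This gives
\begin{align*}
\kk\,\partial_jA_N&=(R^--\tfrac i2\s_j)A_N-A_N(Z^NR^+Z^{-N}-\tfrac i2\s_j),\\
\kk\,\partial_jB_N&=(R^++\tfrac i2\s_j)B_N-B_N(Z^NR^+Z^{-N}+\tfrac i2\s_j).
\end{align*}
The difference $Z^NR^+Z^{-N}-\Lambda_j$ is a sum of fixed smooth functions multiplied by $e^{\pm iN\ta_{jl}}$. By Lemma \ref{LEM:corr}, $A_N$ and $B_N$ converge locally uniformly, say to $A$ and $B$. By the Riemann-Lebesgue lemma, the oscillating terms tend to zero as distributions.

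We pass to the limit, use \eqref{YQ} in the first equation, and transpose the second, noting that $(R^+)^{\mathsf T}=R^-$. The result is
\[
\kk\,\partial_jA=R_jA-A(\Lambda_j-\tfrac i2\s_j),\qquad
\kk\,\partial_jB^{\mathsf T}=B^{\mathsf T}(R_j+K_j)-(\Lambda_j+\tfrac i2\s_j)B^{\mathsf T}.
\]
These equations, for all $j$, show that $A$ and $B$ are smooth. Finally,
\[
\wh\Pi^0=\prod_{l<l'}|z_l-z_{l'}|^{\s_l\s_{l'}/\kk}
\]
is diagonal and satisfies $\kk\,\partial_j\wh\Pi^0=2\Lambda_j\wh\Pi^0$. When we differentiate $F_n=c_\kk^nA\wh\Pi^0B^{\mathsf T}$, the inner terms cancel, and \eqref{ode} follows.
\end{proof}

\begin{lemma}\label{LEM:two}
For $\kk>2$, we have $F_2=|z_1-z_2|^{-2\Dl}P_{12}$.
\end{lemma}

\begin{proof}
The space $V_2^0$ has an orthonormal basis consisting of the singlet $e_0$ and a spin one vector $e_1$, and $\s_1$ exchanges these two vectors. On $V_2^0$, the function $F_2$ depends only on $\ta_{12}\in(0,2\pi)$.

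At $\ta_{12}=\pi$, we have $Z=i\s_1$, so all the factors in \eqref{G} are diagonal in this basis. For even $m$, they fix $e_0$. For odd $m$, the product $T_m^+T_m^0T_m^-$ multiplies $e_0$ by
\[
\beta_1(\kk m+1)\,\beta_1(\kk m-1)\,e^{-\frac2{\kk m}}=\frac{\kk m-2}{\kk m+2}\,e^{-\frac2{\kk m}}.
\]
By \eqref{ck}, the claimed formula holds at $\ta_{12}=\pi$. By \eqref{YQ} and $\Omega_{12}P_{12}=-\frac32P_{12}$, its right-hand side solves the linear equation \eqref{ode}. Hence it holds everywhere.
\end{proof}

The next lemma shows that the two-point function governs a collision inside any correlation function. Its content is that the error tends to zero, although the main term diverges.

\begin{lemma}\label{LEM:fusion}
Let $n\ge4$ and $\kk>6n+2$. Fix distinct $z_2,\dots,z_n\in\T$, and write $P=P_{12}$ and $r=|z_1-z_2|$. As $z_1\to z_2$ on $\T$, both $PF_n$ and $F_nP$ are equal to
\[
r^{-2\Dl}\,P\otimes F_{n-2}(z_3,\dots,z_n)+o(1).
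\]
\end{lemma}

\begin{proof}
Choose integers $M\sim r^{-1/2}$ and $N\sim r^{-2}$. We use a dot for operators attached to the points $z_1,z_2$ and a prime for those attached to $z_3,\dots,z_n$. Write
\[
G_{n,N}=Q\,\Pi^+_{0,M}\,\mathcal M\,(\Pi^-_{0,M})^{\mathsf T},
\qquad
\mathcal M=\Pi^+_{M,N}\Pi^0_{0,N}(\Pi^-_{M,N})^{\mathsf T}.
\]
All these factors are contractions.

\smallskip\noindent
$\bullet$ {\bf Step 1:} \emph{Separation of scales.}
Replacing $z_1$ by $z_2$ changes $T^\eps_m$ by $O(r)$, uniformly in $m$. Indeed, $Z^m$ and $\cos(m\ta_{1l})$ change by $O(mr)$, and they enter $T_m^\eps$ with a factor $O(m^{-1})$. When $z_1=z_2$, the first two factors of the loop act trivially on the singlet. Therefore
\begin{equation}\label{low}
P\,\Pi^\pm_{0,M}=P\otimes\Pi'^{\pm}_{0,M}+O(r^{\frac12}),\qquad
\Pi^\pm_{0,M}P=P\otimes\Pi'^{\pm}_{0,M}+O(r^{\frac12}).
\end{equation}
Let $E$ be the projection onto the kernel of $\s_1+\s_2$. In the same way, $E\,\Pi^0_{0,M}=E\otimes\Pi'^0_{0,M}+O(r^{1/2})$.

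For the modes $M<m\le N$, Lemma \ref{LEM:dec} gives $\Pi^\eps_{M,N}=\dot\Pi^\eps_{M,N}\otimes\Pi'^\eps_{M,N}+O(r^{1/2})$. The dotted operators commute with $E$. Hence both $E\mathcal M$ and $\mathcal ME$ are equal to
\begin{equation}\label{mid}
\mathcal K\otimes\mathcal M'+O(r^{\frac12}),
\qquad\text{where }\
\mathcal K=E\,\dot\Pi^+_{M,N}\dot\Pi^0_{M,N}(\dot\Pi^-_{M,N})^{\mathsf T}.
\end{equation}

\smallskip\noindent
$\bullet$ {\bf Step 2:} \emph{The operator $\mathcal K$.}
Let $\lambda=\gamma_N^{-2}r^{-2\Dl}\les1$. By Lemma \ref{LEM:two} and \eqref{ons}, we have $G_{2,N}=\lambda P+O(r)$. On the other hand, Step 1 applied to the two points $z_1,z_2$ alone gives
\[
G_{2,N}=P\mathcal K(\dot\Pi^-_{0,M})^{\mathsf T}+O(r^{\frac12})
\qquad\text{and}\qquad
P(\dot\Pi^-_{0,M})^{\mathsf T}=P+O(r^{\frac12}).
\]
Thus $(P\mathcal K-\lambda P)(\dot\Pi^-_{0,M})^{\mathsf T}=O(r^{1/2})$. On $V_2^0$, the operator $\dot T_m^-$ is self-adjoint with eigenvalues $1$ and $1-\frac2{\kk m}$. The inverse of $\dot\Pi^-_{0,M}$ on $V_2^0$ therefore has norm $O(M^{2/\kk})$, and
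\begin{equation}\label{K}
P\mathcal K=\lambda P+O(r^{\frac12-\frac1\kk}).
\end{equation}
By \eqref{Texp}, $\dot T_m^+-\dot T_m^-=O(m^{-2})$, so $\dot\Pi^+_{M,N}=\dot\Pi^-_{M,N}+O(r^{1/2})$. Since $\dot\Pi^0_{M,N}$ is diagonal, it follows that $\mathcal K^{\mathsf T}=\mathcal K+O(r^{1/2})$. As $P^{\mathsf T}=P$, the estimate \eqref{K} also holds for $\mathcal KP$.

\smallskip\noindent
$\bullet$ {\bf Step 3:} \emph{Conclusion.}
We have $PQ=QP=P\otimes Q'$ and $PE=EP=P$. Use \eqref{low}, \eqref{mid}, and Step 2 to move $P$ through the factors of $G_{n,N}$, from the left or from the right. We find that both $PG_{n,N}$ and $G_{n,N}P$ are equal to
\[
\lambda\,P\otimes G_{n-2,N}+O(r^{\frac12-\frac1\kk}).
\]
Multiply by $\gamma_N^n\sim r^{-3n/\kk}$. The main term becomes $r^{-2\Dl}P\otimes F_{n-2,N}$, and the error becomes $O(r^{\frac12-\frac{3n+1}\kk})=o(1)$. By \eqref{ons}, replacing $F_{n,N}$ and $F_{n-2,N}$ by their limits produces a further error $O(r^{1-2\Dl})=o(1)$.
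\end{proof}

\subsection{Identification of the limit}\label{SUB:id}

We first recall the local theory of the holomorphic KZ system
\begin{equation}\label{KZ}
\kk\,\partial_{z_j}\Psi=\sum_{l\ne j}\frac{\Omega_{jl}}{z_j-z_l}\Psi
\end{equation}
on $\Inv_n$; see \cite{EFK, Del}. This system is flat. Let
\[
\mathcal D=\{\ta_1<\dots<\ta_n<\ta_1+2\pi\},
\]
and let $\Psi$ be the fundamental solution which is the identity at a fixed point $\ta^0\in\mathcal D$, continued along the convex set $\mathcal D$.

Fix $1\le j<n$, and write $P=P_{j,j+1}$ and $\Omega=\Omega_{j,j+1}$. Use the coordinate $w=z_j-z_{j+1}$, and let $y$ consist of $\frac12(z_j+z_{j+1})$ and the remaining points. The eigenvalues of $\Omega/\kk$ differ by $2/\kk\in(0,1)$. By the Frobenius method, near a point where only $z_j$ and $z_{j+1}$ coincide,
\begin{equation}\label{frob}
\Psi=\mathcal U(w,y)\,w^{\Omega/\kk}\,\Phi(y)\,C_j .
\end{equation}
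Here $\mathcal U$ is holomorphic, depends analytically on $\kk>2$, and satisfies $\mathcal U(0,y)=1$. The matrix $C_j$ is constant and invertible. The matrix $\Phi$ is invertible, commutes with $P$, and solves the equations in $y$ obtained by setting $w=0$. We use \eqref{frob} at a point of the wall $\ta_j=\ta_{j+1}$ of $\mathcal D$.

The operator $1-2P$ exchanges the two tensor factors, and it conjugates $\mathcal U(w,y)$ to $\mathcal U(-w,y)$. Continuing $\Psi$ along the half turn $w\mapsto e^{i\pi}w$ and exchanging the two factors thus gives $\Psi\tau_j$, where
\[
\tau_j=C_j^{-1}(1-2P)e^{i\pi\Omega/\kk}C_j .
\]
The matrices $\tau_j$ are analytic in $\kk$, and the half turns generate the braid group.

The solutions of (W2) with values in $\operatorname{End}(\Inv_n)$ are locally of the form $W=\Psi H\Psi^*$ with $H$ constant. Set $H_j=C_jHC_j^*$. The operator $(1-2P)e^{i\pi\Omega/\kk}$ is unitary and has distinct eigenvalues on the range and the kernel of $P$. Hence
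\begin{equation}\label{braid}
W\text{ satisfies (W1)}
\iff\tau_jH\tau_j^*=H\text{ for all }j
\iff[H_j,P_{j,j+1}]=0\text{ for all }j.
\end{equation}
In this case, \eqref{frob} gives
\begin{equation}\label{L}
\lim_{w\to0}|w|^{2\Dl}W=\Phi(y)PH_jP\,\Phi(y)^*=:L(y).
\end{equation}
The same local description applies at every point where exactly two of the $z_l$ coincide, since single-valuedness forces the commutation with $P$ there as well.

\begin{lemma}\label{LEM:liou}
Let $\kk>2$. If $x\in\Inv_n$ satisfies $P_{j,j+1}C_jx=0$ for all $1\le j<n$, then $x=0$.
\end{lemma}

\begin{proof}
We have $\tau_jx=e^{i\pi/(2\kk)}x$ for all $j$. Hence
\[
f=\prod_{j<l}(z_j-z_l)^{-\frac1{2\kk}}\,\Psi x
\]
is single-valued on $\Conf_n$. Its possible exponents along each diagonal are $0$ and $-2/\kk$, and single-valuedness excludes the latter. Thus $f$ is holomorphic outside a set of codimension two, and so it is entire.

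By \eqref{KZ}, $\kk\sum_jz_j\partial_{z_j}\Psi=\sum_{j<l}\Omega_{jl}\Psi=-\frac{3n}4\Psi$. The entire function $f$ is therefore homogeneous of negative degree, and it vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:main}\,\textup{(i)}]
We argue by induction on the even integer $n$. For $n=2$, existence and identification follow from Lemma \ref{LEM:two}, with $W_2=|z_1-z_2|^{-2\Dl}P_{12}$. Uniqueness follows from Step 4 below. Let $n\ge4$, and suppose that $F_{n-2}$ is the restriction of $W_{n-2}$ for all $\kk>2$. Note that $F_n$ is equivariant under permutations, so Lemma \ref{LEM:fusion} applies to any pair of points.

Since $\frac{z_j}{z_j-z_l}=\frac12-\frac i2\cot(\ta_{jl}/2)$, the function
\[
\tilde\Psi(\ta)=e^{\frac{3i}{4\kk}\sum_l\ta_l}\,\Psi(e^{i\ta_1},\dots,e^{i\ta_n})
\]
solves $\kk\,\partial_j\tilde\Psi=R_j\tilde\Psi$ on $\mathcal D$.

\smallskip\noindent
$\bullet$ {\bf Step 1:} \emph{Right invariance for $\kk>6n+2$.}
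Let $X=F_n(1-Q)$. By \eqref{ode} and \eqref{YQ},
\begin{equation}\label{X}
\kk\,\partial_jX=R_jX+X\big(R_j+K_j(1-Q)\big).
\end{equation}
Fix $j<n$ and set $\xi=PC_j\tilde\Psi^{-1}X$. Then
\begin{equation}\label{xi}
\kk\,\partial_l\xi=\xi\big(R_l+K_l(1-Q)\big),\qquad 1\le l\le n.
\end{equation}
Let $\ta_j\uparrow\ta_{j+1}$ with the other angles fixed, and put $r=|w|$. By the induction hypothesis, $P\otimes F_{n-2}$ vanishes on the orthogonal complement of $\Inv_n$. Lemma \ref{LEM:fusion} thus gives $PX\to0$. Also $\|X\|\les r^{-3/\kk}$ by \eqref{ons}. From \eqref{frob},
\[
\|\xi\|\les r^{\frac3{2\kk}}\big(\|PX\|+r\|X\|\big)=o\big(r^{\frac3{2\kk}}\big).
\]
On the other hand, $\|R_j\|\le\frac3{2r}+O(1)$. By Gronwall's inequality, a non-zero solution of \eqref{xi} satisfies $\|\xi\|\gtrsim r^{3/(2\kk)}$. Therefore $\xi=0$ on $\mathcal D$. This holds for every $j<n$, so Lemma \ref{LEM:liou}, applied to the columns of $\tilde\Psi^{-1}X$, gives $X=0$.

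Now $F_nK_j=0$ by \eqref{YQ}, and \eqref{ode} becomes $\kk\,\partial_jF_n=R_jF_n+F_nR_j$. Hence
\begin{equation}\label{FH}
F_n=\Psi H\Psi^*\quad\text{on }\mathcal D,\qquad H=F_n(\ta^0).
\end{equation}

\smallskip\noindent
$\bullet$ {\bf Step 2:} \emph{Single-valuedness for $\kk>6n+2$.}
By \eqref{frob} and \eqref{FH},
\[
\Phi H_j\Phi^*=w^{-\Omega/\kk}\,\mathcal U^{-1}F_n(\mathcal U^*)^{-1}\,\bar w^{-\Omega/\kk}.
\]
Multiply on the left by $P$ and on the right by $1-P$. Using \eqref{ons}, we see that the result has norm at most
\[
Cr^{\frac1\kk}\big(\|PF_n(1-P)\|+r^{1-\frac3\kk}\big).
\]
This tends to zero by Lemma \ref{LEM:fusion}. Thus $PH_j(1-P)=0$. The other half of Lemma \ref{LEM:fusion} gives $(1-P)H_jP=0$. By \eqref{braid}, the function $W_n=\Psi H\Psi^*$ satisfies (W1) and (W2).

Consider the limit $L$ in \eqref{L} for $j=1$. Since $P(\Omega_{1l}+\Omega_{2l})=0$ for $l\ge3$, the equations for $\Phi$ show that $L$ is independent of $z_2$ and solves (W2) in $z_3,\dots,z_n$. The same is true of $P\otimes W_{n-2}$. The two functions agree on the wall of $\mathcal D$ by Lemma \ref{LEM:fusion}. Hence they agree on the connected set $\Conf_{n-1}$, which proves (W3).

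\smallskip\noindent
$\bullet$ {\bf Step 3:} \emph{Extension to $\kk>2$.}
By Lemma \ref{LEM:corr}, $H=F_n(\ta^0)$ is real-analytic in $\kk\in(2,\infty)$. The identities $H(1-Q)=0$ and $\tau_jH\tau_j^*=H$ hold for large $\kk$, and hence for all $\kk>2$. The first identity and \eqref{X} give \eqref{FH}. The second gives (W1).

The matrix $\Phi C_1=w^{-\Omega/\kk}\mathcal U^{-1}\Psi$ is analytic in $\kk>2$, and so is $L$. On the wall of $\mathcal D$, the identity $L=P\otimes F_{n-2}$ therefore extends to all $\kk>2$, and (W3) follows as in Step 2. Finally, $F_n$ and $W_n$ agree on $\mathcal D$ and are both equivariant under permutations. Thus they agree on $\T^n\cap\Conf_n$.

\smallskip\noindent
$\bullet$ {\bf Step 4:} \emph{Uniqueness.}
Suppose that two families satisfy (W1)--(W3) and agree at order $n-2$. Their difference at order $n$ has the form $\Psi H\Psi^*$. It satisfies \eqref{braid}, and its limit \eqref{L} vanishes for every $j$. Hence $P_{j,j+1}H_j=0$, that is, $P_{j,j+1}C_jH=0$, for every $j$. By Lemma \ref{LEM:liou}, $H=0$.
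\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:main}\,\textup{(ii)}]
Order the points cyclically and let $d_1,\dots,d_n$ be the gaps between neighbors. Then $r_j^{-\Dl}\les d_{j-1}^{-\Dl}+d_j^{-\Dl}$. When we expand the product over $j$, each gap appears with exponent at least $-2\Dl>-1$. Thus $\prod_jr_j^{-\Dl}$ is integrable. The identity \eqref{moments} now follows from Proposition \ref{PROP:chaos}, part (i), \eqref{ons}, and dominated convergence.

For real $\psi$, the matrix $\jb{\Theta,\psi}$ lies in the real span of $\SU(2)$, on which the conjugate of each entry is, up to sign, another entry. Hence \eqref{moments} contains all the joint moments of the real and imaginary parts. By \eqref{tail}, these variables have exponential moments, so the moments determine the law.

It remains to check the symmetries on $W_n$. Invariance under $\Theta\mapsto h_1\Theta h_2$ follows from (W1). The family $\{W_n^*\}$ also satisfies (W1)--(W3), so $W_n^*=W_n$ by uniqueness. This gives invariance under $\Theta\mapsto\Theta^*$. Finally, \eqref{KZ} and $\sum_{l\ne j}\Omega_{jl}=-\frac32$ imply
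\[
\sum_j\Big(z_j^{q+1}\partial_{z_j}+(q+1)\tfrac\Dl2z_j^q\Big)\Psi=0,\qquad q=-1,0,1.
\]
Integrating these identities along the connected group of automorphisms of the disc, we obtain
\[
W_n(z_1,\dots,z_n)=\prod_j|\varphi'(z_j)|^\Dl\;W_n(\varphi(z_1),\dots,\varphi(z_n))
\]
on $\T^n\cap\Conf_n$. By a change of variables in \eqref{moments}, the field $|\varphi'|^\Dl\,\Theta\circ\varphi$ has the same moments as $\Theta$.
\end{proof}

\subsection{Divergence at low level}\label{SUB:div}

\begin{proof}[Proof of Proposition \ref{PROP:div}]
Here $\frac12\le\Dl<\frac34$. Set $s_N=N^{2\Dl-1}$ if $\Dl>\frac12$, and $s_N=\log N$ if $\Dl=\frac12$. Let
\[
D_N(\ta)=\tfrac12\E\tr\big(\Theta_N(1)^*\Theta_N(e^{i\ta})\big),\qquad|\ta|\le\pi.
\]
This is the singlet matrix element of $F_{2,N}$. It is real, even, and positive definite, so its Fourier coefficients $\wh D_N(m)=\int D_N(\ta)\cos(m\ta)\,d\ta$ are non-negative. By Lemma \ref{LEM:two} and \eqref{ons},
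\[
|D_N(\ta)|\les|\ta|^{-2\Dl}
\qquad\text{and}\qquad
\big|D_N(\ta)-|e^{i\ta}-1|^{-2\Dl}\big|\les N^{-1}|\ta|^{-1-2\Dl}.
\]
Consequently, for $m\ge2$,
\[
\wh D_N(0)\ge\int D_N(\ta)(1-\cos m\ta)\,d\ta\ge c\,s_m-CN^{-1}m^{2\Dl}.
\]
Taking $m=\lfloor\delta N\rfloor$ with a small fixed $\delta>0$, we get $\wh D_N(0)\gtrsim s_N$ for large $N$. For each fixed $m$, the difference $\wh D_N(0)-\wh D_N(m)$ is bounded in $N$. Choosing $m$ with $\wh\psi(m)\ne0$, we conclude that
\[
\E|\jb{\Theta_N,\psi}|^2\sim\sum_m\wh D_N(m)|\wh\psi(m)|^2\gtrsim_\psi s_N
\]
for large $N$.

On the other hand, for dyadic $N$, Burkholder's inequality and \eqref{block} give
\[
\|\jb{\Theta_N,\psi}\|_{L^4(\PP)}^2\les_\psi1+\sum_{\substack{M<N\\ \text{dyadic}}}M^{2\Dl-1}\les s_N .
\]
By the Paley-Zygmund inequality, there is $c>0$ such that $\PP(|\jb{\Theta_N,\psi}|^2\ge cs_N)\ge c$ for all large dyadic $N$. Since $s_N\to\infty$, the sequence is not tight.
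\end{proof}

\end{document}
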